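# Area-Minimizing Currents with Smooth Non-Analytic Singular Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article constructs area-minimizing currents in Euclidean space whose singular set is a smooth curve that is not real analytic. The tangent cone at every singular point is the multiplicity-one product of a fixed regular cone with the tangent line of the curve. This disproves the regularity threshold proposed by Mazzeo and Parker, and shows that the analyticity theorem of Halavati and Spolaor fails without an integrability or decay hypothesis. The curve has exact Gevrey order $3/2$. Its Taylor series diverges because of a Stokes phenomenon in the logarithmically slow approach to the tangent cone.

## 1. Introduction

The regular part of a minimal submanifold in a real-analytic metric is real analytic [Mo]. A basic question is how much of this rigidity passes to the singular set. If the metric is merely smooth, very little can be said. Simon [S2] constructed stable minimal hypersurfaces whose singular set is an arbitrary closed subset of a linear subspace, and Liu [Li] showed that these are area-minimizing. Halavati and Spolaor [HS1] made conical singularities accumulate at a cylindrical one.

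In analytic metrics the evidence points the other way. Triple junctions of minimal hypersurfaces are analytic by the work of Kinderlehrer, Nirenberg and Spruck [KNS]. Mazzeo and Parker [MP], extending the perturbation theory of Caffarelli, Hardt and Simon [CHS], constructed nonproduct minimal submanifolds singular along curves, and proved that these curves are analytic. They proposed a general *regularity threshold*: as for free boundaries, the singular set of a minimizer in an analytic metric should be analytic once it is a submanifold of sufficiently high finite regularity.

Halavati and Spolaor [HS2] have since proved this near a multiplicity-one cylindrical cone $C\times\mathbb R^k$, with $C$ regular, when the density stratum has no holes. They assume either that the link of $C$ is integrable, so that Simon's excess decay [S1] applies, or directly that the excess decays like a power of the radius.

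We show that without such an assumption there is no threshold, finite or infinite.

### 1.1. Main Results

A function $\xi$ is of *Gevrey class* $\sigma\geq1$ if $|\xi^{(k)}|\le C^{k+1}k!^{\sigma}$ for all $k$. Class $1$ consists of the analytic functions. Let $S^1=\mathbb R/2\pi\mathbb Z$, and use coordinates $(X,z,t)$ on the flat manifold $\mathbb R^N\times\mathbb R\times S^1$.

**Theorem 1.1.** *There is an $n$-dimensional cone $C\subset\mathbb R^N$, with smooth embedded link, such that for every sufficiently small $\epsilon>0$ there is an $(n+1)$-dimensional integral current $M_\epsilon$ of multiplicity one in $\mathbb R^N\times\mathbb R\times S^1$ with the following properties.*

*(I) $M_\epsilon$ is area-minimizing, and so is its lift to the Euclidean space $\mathbb R^{N+2}$. Its boundary is a closed real-analytic submanifold of $\{|X|=1/10\}$.*

*(II) The singular set of $M_\epsilon$ is the graph $\Gamma_\xi=\{(0,\xi(t),t)\}$ of a function $\xi\in C^\infty(S^1)$.*

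*(III) At every $p\in\Gamma_\xi$ the unique tangent cone is $C\times T_p\Gamma_\xi$, with multiplicity one.*

*(IV) The function $\xi$ is of Gevrey class $3/2$, and of no smaller Gevrey class in any neighborhood of $t=0$. In particular, $\Gamma_\xi$ is not real analytic.*

The currents $M_\epsilon$ converge to the truncated product $C\times\{0\}\times S^1$ as $\epsilon\to0$. Multiplying the lift by $\mathbb R^{k-1}$ gives the following.

**Corollary 1.2.** *For every $k\ge1$ there is an area-minimizing current in a Euclidean space whose interior singular set is a smooth $k$-dimensional submanifold that is not real analytic, and whose tangent cones along it are all congruent to $C\times\mathbb R^k$.*

The density is constant along $\Gamma_\xi$, so there are no holes. Thus the integrability and decay hypotheses in [HS2] cannot simply be omitted.

The mechanism is as follows. The link of $C$ belongs to a family of orbits, with parameter $\phi$, whose volume has a quartic minimum at $\phi=0$. Write $r=|X|=e^{-s}$. As in the work of Adams and Simon [AS], this degeneracy allows convergence to $C$ at the slow rate $s^{-1/2}$. We let the amplitude of the slow mode change sign along the singular set, so that near $t=0$
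$$\phi\approx \epsilon t\,(1+\kappa\epsilon^2t^2s)^{-1/2}$$
for a constant $\kappa>0$. At depth $s$ this expression is holomorphic only in a disc of radius comparable to $s^{-1/2}$. All depths contribute to the position of the singular set, and the total resembles Euler's integral
$$\int_0^\infty\frac{e^{-4s}\,ds}{1+t^2s}\sim\sum_k(-1)^k\,k!\,4^{-k-1}t^{2k}.$$
Much of the proof goes into showing that this divergence is not cancelled in the full nonlinear problem.

**Remark 1.3.** The dimension and codimension of $C$ are very large. We do not decide whether the same phenomenon occurs for hypersurfaces, or whether singular sets in analytic metrics can be fractal.

### 1.2. Outline

Section 2 constructs the cone and reduces the minimal surface system to two variables, by the method of Hsiang and Lawson [HL]. Section 3 isolates the formal series responsible for the divergence. We use the classical convergence criterion of Briot and Bouquet [BB], and verify it with the Lindemann–Weierstrass theorem. Section 4 solves the reduced system and proves Gevrey regularity, treating complex translations as a parameter in the manner of Angenent [An]. Section 5 proves the divergence. Section 6 builds a vanishing calibration, following Lawlor [La] and Zhang's use of products with many factors [Zh], and concludes the proof.

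Throughout, $\theta=0.999$. The parameters are chosen in the following order: an integer $L$, then a large integer $j$ (which determines $n$), and then a small $\epsilon$. Constants may depend on $n$ unless stated otherwise.

## 2. A Degenerate Minimal Cone

We need a minimal orbit that has only one invariant normal deformation in the sphere, and whose volume has a degenerate minimum in that direction.

### 2.1. A Representation of $U(12)$

Divide $\{1,\dots,12\}$ into consecutive blocks $I_1,I_2,I_3$ of size four, and let $H=U(4)^3$ be the block diagonal subgroup. The letters $\alpha,\beta,\gamma$ range over $I_1,I_2,I_3$ respectively.

Let $W$ be the irreducible unitary representation of $U(12)$ with highest weight
$$(2,2,2,2,\ 0,0,0,0,\ -2,-2,-2,-2),$$
and let $v$ be a unit highest weight vector. The matrix units act with $E_{ab}^*=E_{ba}$. Moreover $E_{ab}v=0$ if $a<b$, or if $a\ne b$ lie in the same block. Set
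$$e_{\gamma\alpha}=\tfrac12E_{\gamma\alpha}v,\qquad f_{\gamma\alpha}=\tfrac1{\sqrt{32}}\Big(\sum_\beta E_{\gamma\beta}E_{\beta\alpha}-2E_{\gamma\alpha}\Big)v,\qquad u_{\gamma\alpha}(\phi)=\cos\phi\,e_{\gamma\alpha}+\sin\phi\,f_{\gamma\alpha}.$$
The $e_{\gamma\alpha}$ span an irreducible $H$-module $W_0$ of dimension $16$.

**Lemma 2.1.** *The vectors $e_{\gamma\alpha},f_{\gamma\alpha}$ are orthonormal, and $\operatorname{Hom}_H(W_0,W)$ is spanned by the maps $e_{\gamma\alpha}\mapsto e_{\gamma\alpha}$ and $e_{\gamma\alpha}\mapsto f_{\gamma\alpha}$. For $u=u_{\gamma\alpha}(\phi)$, the sums $G_{kl}=\sum_{a\in I_k,\,b\in I_l}(|E_{ab}u|^2+|E_{ba}u|^2)$ satisfy*
$$G_{12}G_{23}G_{13}=2^{16}P(\sin^2\phi),\qquad P(x)=1+\tfrac18x^2-\tfrac9{512}x^3 .$$

*Proof.* The commutation relations give $|E_{\beta\alpha}v|^2=|E_{\gamma\beta}v|^2=2$. They also give the following values of the raising operators:

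| | $E_{\beta\gamma}$ | $E_{\alpha\beta}$ | $E_{\alpha\gamma}$ |
|---|---|---|---|
| $E_{\gamma\alpha}v$ | $E_{\beta\alpha}v$ | $-E_{\gamma\beta}v$ | $4v$ |
| $\sum_{\beta'}E_{\gamma\beta'}E_{\beta'\alpha}v$ | $6E_{\beta\alpha}v$ | $2E_{\gamma\beta}v$ | $8v$ |

The result is zero if the operator carries a different index from $I_1$ or $I_3$. Orthonormality follows by taking adjoints. We also obtain
$$E_{\beta\gamma}u=\tfrac12(\cos\phi+\sqrt2\sin\phi)E_{\beta\alpha}v,\quad E_{\alpha\beta}u=-\tfrac12(\cos\phi-\sqrt2\sin\phi)E_{\gamma\beta}v,\quad E_{\alpha\gamma}u=2\cos\phi\,v .$$
Now $|E_{ba}u|^2=|E_{ab}u|^2+\langle(E_{aa}-E_{bb})u,u\rangle$, and the weight of $u$ has block sums $7,0,-7$. Hence
$$G_{12}=28+4(\cos\phi-\sqrt2\sin\phi)^2,\quad G_{23}=28+4(\cos\phi+\sqrt2\sin\phi)^2,\quad G_{13}=56+8\cos^2\phi .$$
With $x=\sin^2\phi$, the product is $128(64+8x+9x^2)(8-x)=2^{16}P(x)$.

Both of the stated maps are $H$-equivariant. By the Poincaré–Birkhoff–Witt theorem, the subspace of $W$ on which the center of $H$ acts as on $W_0$ is spanned by the vectors $E_{\gamma\alpha}v$ and $E_{\gamma\beta}E_{\beta'\alpha}v$. It is therefore a quotient of $W_0\otimes(\mathbb C\oplus\mathbb C\oplus\mathfrak{sl}_4)$, where $\mathfrak{sl}_4$ belongs to the middle block. This contains $W_0$ exactly twice. ∎

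### 2.2. The Orbits

Let $L>16$ and identify $\mathbb C^L=W_0\oplus\mathbb C^{L-16}$. The group $U(12)\times U(L)$ acts on $\mathsf E=\operatorname{Hom}(\mathbb C^L,W)$ by $X\mapsto gXk^{-1}$. Define the unit vector $X_\phi\in\mathsf E$ by $X_\phi e_{\gamma\alpha}=\frac14u_{\gamma\alpha}(\phi)$ and $X_\phi=0$ on $\mathbb C^{L-16}$.

The space $W$ has an antiunitary involution that fixes $v$ and commutes with all $E_{ab}$. It induces a conjugation of $\mathsf E$ that fixes each $X_\phi$ and normalizes the action.

**Lemma 2.2.** *The stabilizer of $X_\phi$ is a connected group $H_1\cong H\times U(L-16)$, independent of $\phi$. The vectors fixed by $H_1$ and by conjugation form the real plane spanned by the $X_\phi$. The orbit of $X_\phi$ is orthogonal to this plane. It has dimension $d=32(L-5)$, and its volume is a constant multiple of $P(\sin^2\phi)^{16}$.*

*Proof.* Let $\pi_\phi$ be the projection onto the image of $X_\phi$. The matrix $(\operatorname{tr}\pi_\phi E_{ab})$ is diagonal, with entries $28,0,-28$ on the three blocks. If $gX_\phi=X_\phi k$, then $g$ commutes with this matrix, so $g\in H$. It follows that $k=g|_{W_0}\oplus k'$ with $k'\in U(L-16)$. This identifies $H_1$ and gives $d$. The fixed plane is given by Lemma 2.1.

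A complement to the Lie algebra of $H_1$ is $\mathfrak m_{12}\oplus\mathfrak m_{23}\oplus\mathfrak m_{13}\oplus\mathfrak f$. Here the $\mathfrak m_{kl}\subset\mathfrak u(12)$ are the off-diagonal blocks, and $\mathfrak f$ is the complement of $\mathfrak u(L-16)$ in $\mathfrak u(L)$. The four pieces give mutually orthogonal tangent vectors, because the images of these linear maps lie in different eigenspaces of the center of $H$. For the same reason the first three are orthogonal to the fixed plane. So is the fourth, since a skew-Hermitian matrix has imaginary trace.

The metric on $\mathfrak f$ is independent of $\phi$. Each $\mathfrak m_{kl}$ is an irreducible real $H$-module of dimension $32$, so the metric on it is a multiple of a fixed one. Taking the trace shows that the multiple is proportional to $G_{kl}$. The volume is thus proportional to $(G_{12}G_{23}G_{13})^{16}$. ∎

Now let $j\geq2$, and set
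$$\mathbb R^N=\mathsf E^j,\qquad \mathcal G=(U(12)\times U(L))^j,\qquad Y_\phi=j^{-1/2}(X_\phi,\dots,X_\phi),\qquad n=jd+1 .$$
The orbit of $rY_\phi$ is an oriented closed manifold. Its volume is proportional to $r^{n-1}e^{U(\phi)}$, where
$$U(\phi)=16j\log P(\sin^2\phi)=2j\phi^4+O(\phi^6).$$
We define $C$ to be the cone over $\mathcal G\cdot Y_0$. Its link is a nontrivial product, so $C$ is not a plane.

### 2.3. The Reduced Equations

Given functions $\phi(r,t)$ and $z(r,t)$, let
$$M=\{(g\cdot rY_{\phi(r,t)},\,z(r,t),\,t)\ :\ g\in\mathcal G\}.\tag{2.1}$$
This is an embedded submanifold for $r>0$. Let the indices $1,2$ refer to $r,t$, and write
$$D=r\partial_r=-\partial_s,\qquad p=r\nabla\phi,\qquad q=\nabla z,\qquad g_{ik}=\delta_{ik}+p_ip_k+q_iq_k,\qquad |p|_g^2=g^{ik}p_ip_k .$$

**Lemma 2.3.** *The submanifold $M$ is minimal if and only if*
$$r^2g^{ik}\phi_{ik}+2g^{1k}p_k+(n-1+|p|_g^2)\,p_1=U'(\phi),\tag{2.2}$$
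$$g^{ik}z_{ik}+(n-1+|p|_g^2)\,z_r/r=0.\tag{2.3}$$

*Proof.* The plane $\Pi$ spanned by the $Y_\phi$ is the common fixed set of $H_1^j$, conjugation, and the permutations of the factors. These maps preserve $M$. Hence along the profile surface $f=(rY_\phi,z,t)$ the mean curvature of $M$ is tangent to $\Pi\times\mathbb R\times S^1$. It therefore vanishes exactly when $f$ is critical for $\int r^{n-1}e^{U}dA$.

This says that $g^{ik}f_{ik}-\nabla\log(r^{n-1}e^U)$ is tangent to $f$. In the frame $Y_\phi,\partial_\phi Y_\phi,\partial_z,\partial_t$, this vector has components
$$\Big(-\frac{n-1+|p|_g^2}{r},\ \ \frac{r^2g^{ik}\phi_{ik}+2g^{1k}p_k-U'}{r},\ \ g^{ik}z_{ik},\ \ 0\Big).$$
Since the last component is zero, it is tangent if and only if it is a multiple of $f_r=(1,p_1,z_r,0)$. ∎

## 3. The Slow Mode and Its Stokes Constant

This section concerns formal power series in $\phi$. For solutions independent of $t$, with $z=0$, equation (2.2) becomes
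$$D^2\phi=(1+(D\phi)^2)(U'(\phi)-nD\phi).\tag{3.1}$$
Its slowly decaying solutions formally obey $D\phi=w(\phi)$, where $w=O(\phi^3)$ is the odd series determined by
$$w=\frac{U'}n-\frac{ww'}{n(1+w^2)}.\tag{3.2}$$
With $c_0=16/d$ we have
$$w=\tfrac\kappa2\phi^3+\cdots,\qquad\kappa=c_0\frac{n-1}n .$$
The effect of this mode on the singular set will be described by the even series $\psi$ and $\Xi$ determined by
$$w\psi'+(n+2+nw^2)\psi=w^2,\qquad w\,\Xi'+4\,\Xi=\psi.\tag{3.3}$$
We show that $w$ and $\psi$ diverge at most mildly when $n$ is large, whereas $\Xi$ diverges at a definite rate.

### 3.1. Uniform Bounds

For $f=\sum f_i\phi^i$, set $|f|_{\rho,k}=\sum_{i\le k}|f_i|\rho^i$. This is an algebra norm modulo $\phi^{k+1}$, in which $\phi\partial_\phi$ has norm $k$.

**Lemma 3.1.** *There are $c,C>0$, independent of $n$, such that if $\rho^2(1+k/n)\le c$, then*
$$|\phi^{-3}w-\kappa/2|_{\rho,k}\le C\rho^2(1+k/n),\qquad |n\psi|_{\rho,k}\le C .$$

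*Proof.* For $\omega=\phi^{-3}w$, equation (3.2) reads
$$\omega=\frac{U'}{n\phi^3}-\frac{\phi^2\omega\,(3\omega+\phi\omega')}{n(1+\phi^6\omega^2)} .$$
If $|\omega|_{\rho,k}\le\kappa$, the right side is within $C\rho^2(1+k/n)\le\kappa/2$ of $\kappa/2$. Iteration from $\omega=\kappa/2$ stabilizes modulo $\phi^{k+1}$, which proves the first bound.

For the second, write $n\psi=w^2-(n^{-1}w\partial_\phi+2/n+w^2)(n\psi)$. The operator in parentheses has norm at most $1/2$. ∎

Call a series *controlled* if $|f_k|\le C^{k+1}(1+k/n)^{k/2}$ with $C$ independent of $n$. By Lemma 3.1, $\phi^{-3}w$ and $n\psi$ are controlled. The factor $(1+k/n)^{k/2}$ is supermultiplicative in $k$. Hence controlled series are closed under products and under composition with analytic functions. They are also closed under differentiation, integration, and division by $\phi$. We may therefore write
$$\frac4w=\frac{2A}{\phi^3}-\frac{2\nu}\phi+\frac{\Upsilon'}\Upsilon,\qquad A=\frac4\kappa,$$
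where $\Upsilon=1+O(\phi^2)$ is even and controlled, and $\nu\in\mathbb R$ is bounded in $n$. Define $\Psi_k$ by
$$\Upsilon\,\Xi=\sum_k\Psi_k\phi^{2k}.$$

### 3.2. Nonvanishing of the Stokes Constant

**Proposition 3.2.** *The integer $L$ can be chosen so that, for all sufficiently large $j$,*
$$|\Psi_K|^{1/K}=(1+o(1))\frac{\kappa K}{4e}\qquad\text{as }K\to\infty .$$

*Proof.* Put $y=\phi^2$, and write $\phi^3\Upsilon\psi/(2w)=\sum\gamma_ky^k$. By (3.3), the series $\Psi=\Upsilon\Xi$ satisfies
$$y^2\Psi_y+(A-\nu y)\Psi=\sum\gamma_ky^k .$$
Thus $A\Psi_k+(k-1-\nu)\Psi_{k-1}=\gamma_k$. Multiplying by $a_k=(-A)^k/\Gamma(k-\nu)$ and summing gives
$$A\,a_K\Psi_K=\sum_{k\le K}a_k\gamma_k .$$
We have $|a_k|\le C^{k+1}/k!$ and $|n\gamma_k|\le C^{k+1}(1+2k/n)^k$. Hence the series $S_n=n\sum_ka_k\gamma_k$ converges uniformly for large $n$. By Stirling's formula, it suffices to show that $S_n\ne0$.

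As $n\to\infty$, we have coefficientwise
$$w\to w_\infty=c_0\,\partial_\phi\log P(\sin^2\phi),\qquad n\psi\to \frac{w_\infty^2}{1+w_\infty^2}.$$
So $S_n$ converges to the sum $S_\infty$ formed from these convergent series. We show that $S_\infty\neq0$. From now on $A=4/c_0$, $\nu$ and $\Upsilon$ denote the limiting objects.

The function $\mathcal I=e^{-A/y}y^{-\nu}\Upsilon$ satisfies, in the variable $x=\sin^2\phi$,
$$d\log\mathcal I=\frac{4\,d\phi}{w_\infty}=2(L-5)\,\frac{P(x)\,dx}{x(1-x)P'(x)} .$$
The last fraction vanishes at infinity. It has a double pole at $0$ and simple poles at $1$ and $128/27$, all with rational residues. Choose $L-5$ divisible by their denominators. Then $\nu\in\mathbb Z$, and $\mathcal I$ is a nonzero constant times $e^{-A/x}R(x)$. Here $R\in\mathbb Q(x)$ has all its finite zeros and poles in $\{0,1,128/27\}$.

Expanding $e^{-A/y}$ shows that $(-A)^{-\nu-1}S_\infty$ is the residue at $y=0$ of the form
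$$e^{-A/y}y^{-\nu-2}\sum_k\big(\lim n\gamma_k\big)y^k\,dy=\mathcal I\,\frac{w_\infty\,d\phi}{1+w_\infty^2}.$$
Up to a nonzero constant, this form equals
$$e^{-A/x}R(x)\,\frac{PP'}{Q}\,dx,\qquad Q=P^2-4c_0^2\,x(x-1)P'^2 .\tag{3.4}$$
The residue of (3.4) at $0$ is minus the sum of its other residues on the Riemann sphere. The residue at a pole $a\neq0$, including $a=\infty$, is an algebraic number times $e^{-A/a}$. The exponents $-A/a$ are distinct algebraic numbers. By the Lindemann–Weierstrass theorem [Ba, Theorem 1.4], exponentials of distinct algebraic numbers are linearly independent over $\overline{\mathbb Q}$. It is therefore enough to find one nonzero residue at a point $a\ne0$.

The polynomial $P$ has a simple zero at $x=8$. If $L$ is large, then $c_0$ is small, and each of the two factors $P\pm2c_0\sqrt{x(x-1)}\,P'$ of $Q$ has a simple zero near $8$. At these zeros $PP'\ne0$, so they are distinct. They are thus simple poles of (3.4). ∎

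We fix such an $L$, and take $j$ large enough that the proposition holds and $n\ge10^4$.

## 4. Construction of the Submanifolds

The slow mode cannot be treated as a small perturbation over an infinite range of $s$. We remove it by a change of unknown, after which the system becomes a perturbation of two Laplace equations.

### 4.1. Variation of Constants

Let $w_0$ be the Taylor polynomial of $w$ of degree $11$. Let $\Phi(s,b)$ solve
$$\partial_s\Phi=-w_0(\Phi),\qquad\Phi(0,b)=b,$$
and put $B=\Phi_{bb}/\Phi_b$.

**Lemma 4.1.** *For some $b_*>0$, the function $\Phi(s,\cdot)$ is holomorphic on $\{|b|<b_*,\ \sqrt{\kappa s}\,|\operatorname{Im}b|<\theta\}$. On this set,*
$$|\Phi|\asymp\frac{|b|}{(1+s|b|^2)^{1/2}},\qquad|\Phi_b|\asymp\frac1{(1+s|b|^2)^{3/2}},\qquad|B|\le C(1+s)^{1/2}.$$
*The constants, including $b_*$, are independent of $n$.*

*Proof.* For $0\le s'\le s$, both factors of $1+\kappa s'b^2=(1+i\sqrt{\kappa s'}b)(1-i\sqrt{\kappa s'}b)$ have real part at least $1-\theta$. Hence $|b^{-2}+\kappa s'|\asymp|b|^{-2}+s'$.

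Since $\partial_s\Phi^{-2}=\kappa+O(\Phi^2)$, a continuity argument gives $\Phi^{-2}=(b^{-2}+\kappa s)(1+O(|b|^2))$ when $b_*$ is small. The other bounds follow from $\Phi_b=w_0(\Phi)/w_0(b)$ and $B=-\int_0^sw_0''(\Phi)\Phi_b\,ds'$. ∎

We substitute $\phi=\Phi(s,b(r,t))$. With $\mathbf e=(1,0)$, and with $w_0$ and $w_0'$ evaluated at $\Phi$,
$$p=w_0\mathbf e+\Phi_b\,r\nabla b,$$
$$r^2\nabla^2\phi=(w_0'-1)w_0\,\mathbf e\otimes\mathbf e+\Phi_b\big[r^2\nabla^2b+w_0'(\mathbf e\otimes r\nabla b+r\nabla b\otimes\mathbf e)+B\,r^2\nabla b\otimes\nabla b\big].$$
Abbreviate $\mathsf jb=(r\nabla b,\,r^2\nabla^2b)$ and $\mathsf jz=(z_r,\,r\nabla^2z)$.

If $\mathsf jb=0$ and $z_r=0$, the difference of the two sides of (2.2) is
$$\mathcal E(\Phi)=\frac{w_0w_0'}{1+w_0^2}+nw_0-U'=O(\Phi^{13}),$$
whatever the value of $z_t$. If only $\mathsf jb=0$, the additional terms contain the factor $w_0(\Phi)z_r=\Phi_bw_0(b)z_r$. All terms involving $\mathsf jb$ contain the factor $\Phi_b$.

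Divide (2.2) by $\Phi_b$, and write $\Delta_\ell=\partial_r^2+\frac{\ell-1}r\partial_r+\partial_t^2$. The system for $\mathbf u=(b,z)$ becomes
$$\begin{aligned}r^2\Delta_{n+2}b&=F_1:=b^3a(s,b)+A_1\cdot\mathsf jb+B\,A_2(\mathsf jb,\mathsf jb)+w_0(b)\,z_rA_3,\\ r\Delta_nz&=F_2:=A_4\cdot\mathsf jz .\end{aligned}\tag{4.1}$$
Here the $A_i$ are holomorphic functions of $(\phi,p,q)$ near $0$, with $A_1(0)=0$ and $A_4(0)=0$. The function $a=-\mathcal E(\Phi)/(b^3\Phi_b)$ is holomorphic in $b$, and $|a|\le C|\Phi|^{10}\le C(1+s)^{-5}$.

### 4.2. Function Spaces

We consider complex-valued functions on $(0,2]\times S^1$. For $s\ge0$, let $[f]_s$ be the supremum over $t_0$ of the $C^{0,1/2}$ norm of
$$(\varrho,\tau)\mapsto f(e^{-s}\varrho,\ t_0+e^{-s}\tau)\qquad\text{on }[\tfrac12,2]\times[-1,1].$$
Several entries in the bracket denote the sum of their norms. Put $\mu(s)=(1+s)^{-3}$. For $\lambda\in\{\frac12,200\}$, define
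$$\begin{aligned}\|\mathbf u\|&=\sup_s\big([b,z,\nabla z]_s+\mu^{-1}[\mathsf jb]_s+e^{s/2}[\mathsf jz]_s\big),&\|F\|'&=\sup_s\big(\mu^{-1}[F_1]_s+e^{s/2}[F_2]_s\big),\\ \|\mathbf u\|_\lambda&=\sup_s\Big(e^{-\lambda s}[b,\mathsf jb,\nabla z,\mathsf jz]_s+\frac{[z]_s}{1+e^{(\lambda-1)s}}\Big),&\|F\|'_\lambda&=\sup_se^{-\lambda s}[F_1,F_2]_s .\end{aligned}$$

The operator $\Delta_\ell$ is the Laplacian of $\mathbb R^\ell\times\mathbb R$ acting on functions radial in the first factor. Let $\Delta_\ell^{-1}$ be convolution with its fundamental solution. For $F$ supported in $r\le1/2$, set
$$\mathcal SF=\big(\Delta_{n+2}^{-1}(r^{-2}F_1),\ \Delta_n^{-1}(r^{-1}F_2)\big).$$

**Lemma 4.2.** *We have $\|\mathcal SF\|\le C\|F\|'$ and $\|\mathcal SF\|_\lambda\le C\|F\|'_\lambda$.*

*Proof.* Suppose that $[f]_s\le\omega(e^{-s})$, where $\omega$ is one of the weights $\mu$, $r^{3/2}$, $r^{-\lambda}$, $r^{1-\lambda}$. We claim that for $k=0,1,2$ and $r=e^{-s}$,
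$$[r^k\nabla^k\Delta_\ell^{-1}(r^{-2}f)]_s\le C\omega(r)+Cr^k\int_r^1\omega(\varrho)\varrho^{-k-1}d\varrho,$$
where the derivatives are taken in $\mathbb R^\ell\times\mathbb R$.

The integral in $t$ of the absolute value of a $k$-th derivative of the kernel is at most $C|x-x'|^{2-\ell-k}$, for $x,x'\in\mathbb R^\ell$. Split $f$ smoothly at radius $8r$. The inner part has potential $O(\omega(r))$ at radii comparable to $r$, and interior Schauder estimates bound its derivatives. For the outer part we differentiate the kernel, which gives the integral term. This proves the claim.

The lemma follows by applying the claim to $f=F_1$ and $f=rF_2$. Note that $z_r/r$ is a component of the Hessian of $z$ on $\mathbb R^n\times\mathbb R$. ∎

For integers $m\ge3$, let $\chi_m(s)$ be cutoff functions with uniformly bounded derivatives. We take them supported in $[1,m]$, equal to $1$ on $[2,m-1]$, and with $\chi_{m+1}=\chi_m$ for $s\le m-1$. Put $\mathcal T_m\mathbf u=\mathcal S(\chi_mF(\mathbf u))$.

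We perturb the following solution of the linearized system:
$$\mathbf u_\circ=(b_\circ,z_\circ)=\epsilon\,\big(h_{n+2}(r)\sin t,\ h_n(r)\cos t\big).$$
Here $h_\ell$ is the radial solution of $\Delta h=h$ on $\mathbb R^\ell$ with $h_\ell(0)=1$, so that $1\le h_\ell\le e^{r^2/2\ell}$. Write $\mathbf u^\tau(r,t)=\mathbf u(r,t+\tau)$. Fix $C_0$ such that $\|\mathbf u_\circ^\tau\|\le(C_0-1)\epsilon$ for complex $|\tau|\le1$. Call $\mathbf u$ *$m$-admissible* if
$$\|\mathbf u\|\le C_0\epsilon\qquad\text{and}\qquad\sqrt{\kappa m}\,\sup|\operatorname{Im}b|\le\theta^2 .$$
This is a convex condition. For the rest of this section, constants are independent of $m$ and $\epsilon$.

**Lemma 4.3.** *On $m$-admissible functions, $\|\chi_mF(\mathbf u)\|'\le C\epsilon^2$. Moreover, $\mathcal T_m$ has Lipschitz constant at most $C\epsilon$ for each of the norms $\|\cdot\|$ and $\|\cdot\|_\lambda$.*

*Proof.* For $s\le m$, the values of $b$ lie at distance at least $c(1+s)^{-1/2}$ from the boundary of the domain in Lemma 4.1. By Cauchy's estimates, each $b$-derivative of $\Phi_b$, $B$ or $a$ costs a factor $C(1+s)^{1/2}$. By the differential equation for $\Phi$, derivatives in $s$ cost nothing. The Hölder seminorm of $b$ at depth $s$ is at most $C\epsilon\mu$.

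As functions of $b$, measured in $[\,\cdot\,]_s$, the coefficients therefore obey the following bounds:

| | $\Phi$ | $\Phi_b$ | $B$ | $a$ |
|---|---|---|---|---|
| size | $C\epsilon$ | $C$ | $C(1+s)^{1/2}$ | $C\mu$ |
| Lipschitz constant | $C$ | $C(1+s)^{1/2}$ | $C(1+s)$ | $C\mu$ |

Consequently $(\phi,p,q)$ has size $C\epsilon$, and is uniformly Lipschitz in $(b,\mathsf jb,\nabla z)$. Let $\delta$ denote the difference of the values at two admissible functions. Estimating (4.1) term by term gives
$$\begin{aligned}[\chi_m\delta F_1]_s&\le C\epsilon\big(\mu\,[\delta b,\nabla\delta z]_s+[\mathsf j\delta b,\mathsf j\delta z]_s\big),\\ [\chi_m\delta F_2]_s&\le C\epsilon\big(e^{-s/2}[\delta b,\mathsf j\delta b,\nabla\delta z]_s+[\mathsf j\delta z]_s\big).\end{aligned}$$
Both assertions now follow from $F(0)=0$ and Lemma 4.2. ∎

### 4.3. Holomorphic Approximations

Set
$$\delta_m=\min\Big\{10^{-2},\ \frac{\theta^3}{\epsilon\sqrt{\kappa m}}\Big\}.$$

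**Proposition 4.4.** *For small $\epsilon$ there are real solutions $\mathbf u_m=(b_m,z_m)$ of $\mathbf u_m=\mathbf u_\circ+\mathcal T_m\mathbf u_m$, with $b_m$ odd and $z_m$ even in $t$. The translates $\mathbf u_m^\tau$ extend holomorphically to $|\tau|<\delta_m$ as $m$-admissible functions, and*
$$\|\mathbf u_m^\tau-\mathbf u_\circ^\tau\|\le C\epsilon^2,\qquad\|(\mathbf u_m^\tau-\mathbf u_\circ^\tau)-(\mathbf u_m-\mathbf u_\circ)\|\le C\epsilon^2|\tau| .\tag{4.2}$$
*For $|\tau|<\delta_{m+1}$ we also have*
$$\|\mathbf u_{m+1}^\tau-\mathbf u_m^\tau\|_\lambda\le C\epsilon^2\mu(m)e^{-\lambda m}.\tag{4.3}$$

*Proof.* Real functions with $\|\mathbf u-\mathbf u_\circ\|\le\epsilon$ are admissible. The contraction principle gives $\mathbf u_m$, and the iteration preserves the parities.

For complex $|\tau|<\delta_m$, consider the ball
$$\|(\mathbf u-\mathbf u_\circ^\tau)-(\mathbf u_m-\mathbf u_\circ)\|\le\epsilon^{3/2}|\tau| .$$
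Its elements satisfy
$$|\operatorname{Im}b|\le\epsilon e^{2/n}\sinh|\tau|+\epsilon^{3/2}|\tau|\le\epsilon|\tau|/\theta,$$
so they are $m$-admissible. They also satisfy $\|\mathbf u-\mathbf u_m\|\le C\epsilon|\tau|$, and hence $\|\mathcal T_m\mathbf u-\mathcal T_m\mathbf u_m\|\le C\epsilon^2|\tau|$. Thus $\mathbf u\mapsto\mathbf u_\circ^\tau+\mathcal T_m\mathbf u$ is a contraction of this ball, and its fixed point satisfies (4.2).

The iterates of the center are holomorphic in $\tau$, so the fixed point is holomorphic too. For real $\tau$ it equals $\mathbf u_m^\tau$, by translation invariance and the uniqueness of admissible fixed points.

Finally,
$$\mathbf u_{m+1}^\tau-\mathbf u_m^\tau=\mathcal T_m\mathbf u_{m+1}^\tau-\mathcal T_m\mathbf u_m^\tau+\mathcal S\big((\chi_{m+1}-\chi_m)F(\mathbf u_{m+1}^\tau)\big).$$
The last source is supported in $|s-m|\le1$ and has size $C\epsilon^2\mu(m)$. Lemmas 4.2 and 4.3 give (4.3). ∎

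**Corollary 4.5.** *The limit $\mathbf u=\lim\mathbf u_m$ exists and satisfies $\|\mathbf u\|\le C_0\epsilon$. The functions $\phi=\Phi(s,b)$ and $z$ solve (2.2)–(2.3) for $0<r<e^{-2}$, and*
$$|\phi|+|p|+|r^2\nabla^2\phi|+|\nabla z|+|r\nabla^2z|\le C\epsilon .\tag{4.4}$$
*As $r\to0$, the quantities $\phi$, $p$ and $z_r$ tend to zero uniformly, and $z(r,\cdot)$ converges in $C^\infty(S^1)$ to a function $\xi$ of Gevrey class $3/2$.*

*Proof.* Convergence follows from (4.3) with $\lambda=\frac12$. The bounds on $\phi$, $p$ and the derivatives of $z$ follow from the definition of $\|\cdot\|$ and Lemma 4.1.

By (4.3), $|z_{m+1}-z_m|\le Ce^{-m/2}$ on the strip $|\operatorname{Im}t|<\delta_{m+1}$, uniformly in $r$. Since $\delta_m^{-1}\le C\sqrt m$, Cauchy's estimates give
$$|\partial_t^kz|\le C^{k+1}k!\sum_mm^{k/2}e^{-m/2}\le C_1^{k+1}k!^{3/2}.$$
As $z_r$ is bounded, $z(r,\cdot)$ converges uniformly as $r\to0$, and hence in $C^\infty$. ∎

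## 5. Divergence of the Taylor Series

We now compare the Taylor series of $\xi$ at $t=0$ with the series $\Xi$ of Section 3. The coefficient of order $2K$ is produced at depths $s$ comparable to $K$. There the $t$-derivatives in (2.2)–(2.3) carry exponentially small factors, so the system can be analyzed as an ordinary differential equation in an algebra of truncated power series.

### 5.1. Truncated Taylor Series

Let $K$ be a large integer, and set
$$s_1=\frac K{100},\qquad r_1=e^{-s_1},\qquad\rho(s)=\frac{\theta^4}{\epsilon\sqrt{\kappa s}} .$$
We identify a function of $(r,t)$ with its Taylor series at $t=0$, whose coefficients are functions of $s$. For a fixed integer $i\geq0$, define the algebra norms
$$\|f\|_s=\sum_{k\le2K+i}|f_k|\,\rho(s)^k .$$
Each estimate below holds for every fixed $i$, once $K$ is large. Constants may now depend on $i$ and $\epsilon$, but not on $K$ or $s$. For $s'\ge s\ge s_1$,
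$$\|f\|_{s'}\le\|f\|_s\le(s'/s)^{K+i/2}\|f\|_{s'}\le e^{101(s'-s)}\|f\|_{s'} .\tag{5.1}$$

Write $f=\mathcal O(\omega)$ if, for each $i$, there is a constant $C$ such that $\|f(s)\|_s\le Cs^C\omega(s)$ for all $s\ge s_1$ and all large $K$. This class is preserved by $\partial_t$, since a derivative raises $i$ by one and costs at most $Cs^{3/2}$.

**Lemma 5.1.** *For $s\ge s_1$ the following hold.*

*(A) $\|\phi\|_s\le C_*s^{-1/2}$, where $C_*$ is independent of $n$ and $\epsilon$. Also $\|D\phi\|_s+\|z_r\|_s\le C/s$.*

*(B) $\|b-\epsilon t\|_s\le\frac12(1-\theta)\epsilon\rho(s)$.*

*(C) $\|\partial_t^kz\|_s\le C_k$, $\ \|z_{tt}+\epsilon\|_s\le\epsilon/2$, and $\|z_t\|_s\le C\rho(s)$.*

*Proof.* Let $m=\lceil s\rceil$. Then $\rho(s)\le\theta^{1/2}\delta_m$. So for holomorphic functions, $\|\cdot\|_s$ is bounded by an absolute constant times the supremum on $|t|<\delta_m$.

Write $\mathbf u=\mathbf u_m+\sum_{m'\ge m}(\mathbf u_{m'+1}-\mathbf u_{m'})$. By (4.3) with $\lambda=200$, the $m'$-th term changes $b$, $\phi$, $D\phi$ and $z_r$ at depth $s$ by at most $C\mu(m')e^{-200(m'-s)}$ on $|t|<\delta_{m'+1}$. By (5.1), these changes sum to at most $C\mu(s)$ in $\|\cdot\|_s$, which is negligible. It thus suffices to prove (A) and (B) for $\mathbf u_m$.

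For $\mathbf u_m$, part (A) follows from admissibility and Lemma 4.1. Since $b_m-b_\circ$ vanishes at $t=0$, (4.2) bounds it by $C\epsilon^2\delta_m$ on $|t|<\delta_m$, with $C$ independent of $\epsilon$. Also $\|b_\circ-\epsilon t\|_s=o(\rho(s))$. This gives (B) for small $\epsilon$.

For (C), the terms with $m'\ge m$ change $z$ by at most $Ce^{-s}e^{-200(m'-s)}$. They remain negligible after differentiation. For the terms with $m'<m$, we use (4.3) with $\lambda=\frac12$ and Cauchy's estimates, and for $z_3-z_\circ$ we use (4.2). This gives
$$\|\partial_t^k(z-z_\circ)\|_s\le C_k\epsilon^2\sum_{m'}m'^{\,k/2}e^{-m'/2},$$
with $C_k$ independent of $\epsilon$. The first two bounds follow, and the third holds because $z_t$ is odd. ∎

Increase $C_*$, independently of $n$, so that $C_*^{-2}\le\kappa(\theta^{-6}-\theta^{-1})$. Suppose that $f$ has no constant term and $\|f\|_s\le2C_*s^{-1/2}$. Then
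$$\|f\|_s^2\Big(1+\frac{2K+i}n\Big)\le4C_*^2\Big(\frac1{s_1}+\frac{201}n\Big).$$
We take $j$ large enough that this is small. Lemma 3.1 and the coefficient bounds following it then give
$$\begin{gathered}\|w(f)\|_s,\ \|w_0(f)\|_s\le\frac\kappa{2\theta}\|f\|_s^3,\qquad\|w'(f)\|_s\le C\|f\|_s^2,\\ \|(w-w_0)(f)\|_s\le C\|f\|_s^5,\qquad\|\psi(f)\|_s+\|\Upsilon(f)\|_s\le C .\end{gathered}\tag{5.2}$$

The next lemma eliminates the rapidly growing solutions of the radial equations.

**Lemma 5.2.** *Suppose that $Df+(n+a)f=\mathcal O(\omega)$, where $\omega$ is nonincreasing in $s$ and $\|a\|_s\le n/4$. If $f=\mathcal O(r^{-1})$, then $f=\mathcal O(\omega)$.*

*Proof.* Since $D=-\partial_s$, we have almost everywhere
$$\frac d{ds}\|f\|_s\ge\Big(\frac{3n}4-101\Big)\|f\|_s-Cs^C\omega\ \ge\ \frac n2\|f\|_s-Cs^C\omega .$$
Multiply by $e^{-ns/2}$ and integrate from $s$ to infinity. ∎

### 5.2. Reduction to the Slow Flow

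Put $\zeta=z_r/r$, so that $Dz=r^2\zeta$.

**Lemma 5.3.** *We have $\zeta=\mathcal O(1)$ and $D\phi=w(\phi)+\mathcal O(r^2)$.*

*Proof.* By Lemma 5.1, $\|p\|_s$ and $\|q\|_s$ tend to zero as $K\to\infty$, uniformly for $s\ge s_1$. Equation (2.3) reads
$$g^{11}(D\zeta+\zeta)+(n-1+|p|_g^2)\zeta=-g^{22}z_{tt}-2g^{12}\partial_tz_r=\mathcal O(1).\tag{5.3}$$
Lemma 5.2 gives $\zeta=\mathcal O(1)$.

It follows that $q_1$, $p_2$ and $g^{12}$ are $\mathcal O(r)$, and that $1/g^{11}=1+p_1^2+\mathcal O(r^2)$. So (2.2) agrees with (3.1) up to $\mathcal O(r^2)$. By (3.2), the difference $f=p_1-w(\phi)$ satisfies
$$Df+(n+a)f=\mathcal O(r^2),\qquad a=nw^2+w'-(p_1+w)(U'-np_1).$$
Since $\|a\|_s$ is small by (5.2), Lemma 5.2 applies again. ∎

Let $\phi^*(s)$, for $s\ge0$, be the formal series in $t$ that solves
$$\partial_s\phi^*=-w(\phi^*),\qquad\phi^*(s_1)=\phi(s_1).$$
Since $\phi$ is odd in $t$, this is a triangular system, and the coefficients of $\phi^*$ are polynomials in $s$. Set $\hat b=\phi^*(0)$.

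**Lemma 5.4.** *We have*
$$\|\hat b-\epsilon t\|_{s_1}\le(1-\theta)\epsilon\rho(s_1),\qquad\phi-\phi^*=\mathcal O(r_1^2).$$
*Moreover, $\|\phi^*(s')\|_s\le C_*s^{-1/2}$ whenever $s\geq s_1$ and $0\le s'\le s$.*

*Proof.* Let $f(s')$ be a series without constant term that follows the flow of $-w$ or of $-w_0$. By (5.2), $\frac d{ds'}\|f\|_s^{-2}\ge-\kappa/\theta$. Hence
$$\|f(0)\|_s\le\theta^3(\kappa s)^{-1/2}\quad\Longrightarrow\quad\|f(s')\|_s\le C_*s^{-1/2}\ \text{ for }0\le s'\le s.\tag{5.4}$$

By Lemma 5.1(B), this applies at $s=s_1$ to $\Phi(s',b(s_1))$, which agrees with $\phi^*$ at $s'=s_1$. By (5.2), the two vector fields differ by $O(s_1^{-5/2})$ and have Lipschitz constant $O(1/s_1)$. Gronwall's inequality on $[0,s_1]$ gives $\|\hat b-b(s_1)\|_{s_1}=O(s_1^{-3/2})$. This proves the bound on $\hat b$.

As $\hat b$ has no constant term, $\|\hat b\|_s\le(2-\theta)\epsilon\rho(s)\le\theta^3(\kappa s)^{-1/2}$ for all $s\ge s_1$. So (5.4) gives the bound on $\phi^*$. Finally, Lemma 5.3 gives
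$$\frac d{ds}\|\phi-\phi^*\|_s\le\frac Cs\|\phi-\phi^*\|_s+Cs^Cr^2,$$
and integration from $s_1$ completes the proof. ∎

### 5.3. The Equation for the Singular Set

Let $J=1+z_t^2$, and let $\mathcal Z$ be the ring of polynomials in $J^{-1}$ and the derivatives $\partial_t^kz$ with $k\ge1$. Each $Y\in\mathcal Z$ satisfies $\|Y\|_s\le C$ and $DY=\mathcal O(r^2)$. Its value $Y^*$ at $s=s_1$ therefore satisfies $Y-Y^*=\mathcal O(r_1^2)$. Define $\zeta_0\in\mathcal Z$ and $\eta$ by
$$\zeta_0=-\frac{z_{tt}}{nJ},\qquad\zeta=\zeta_0+r^2\eta .$$

**Lemma 5.5.** *We have $\eta=\mathcal O(1)$. There are $Y_0,\dots,Y_3\in\mathcal Z$ such that $D\zeta_0=r^2Y_3+\mathcal O(r^4)$ and*
$$D\eta+(n+2+np_1^2)\eta=Y_2\phi_t^2+Y_1p_1\phi_t+Y_0+\mathcal O(r^2),\qquad Y_2=\Big(1+\frac1n\Big)\frac{z_{tt}}{J^2}.\tag{5.5}$$

*Proof.* The identity $g^{ik}g_{ik}=2$ gives $g^{11}+|p|_g^2=2-g^{22}-|q|_g^2$. So (5.3) becomes
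$$g^{11}D\zeta+n\zeta+\frac{z_{tt}}J+\Big(g^{22}-\frac1J\Big)(z_{tt}-J\zeta)+2rg^{12}(\zeta_t-z_t\zeta^2)-r^2g^{11}\zeta^3=0.\tag{5.6}$$
The last three terms are $\mathcal O(r^2)$. Lemma 5.2 gives $\zeta-\zeta_0=\mathcal O(r^2)$, that is, $\eta=\mathcal O(1)$. Hence $Dz=r^2\zeta_0+\mathcal O(r^4)$, and the chain rule gives the statement about $D\zeta_0$.

Inverting $g$, we find, up to errors $\mathcal O(r^2)$,
$$\frac{g^{22}-1/J}{r^2g^{11}}=-\frac{\phi_t^2-2\zeta_0z_tp_1\phi_t-\zeta_0^2z_t^2}{J^2},\qquad\frac{g^{12}}{rg^{11}}=-\frac{p_1\phi_t+\zeta_0z_t}J,\qquad\frac1{g^{11}}=1+p_1^2 .$$
Divide (5.6) by $r^2g^{11}$, and use $z_{tt}-J\zeta_0=(1+1/n)z_{tt}$. This gives (5.5). ∎

We now solve (5.5) with frozen coefficients. Put $w_*=w(\hat b)$ and
$$\Lambda=Y_2^*\,\hat b_t^{\,2}+Y_1^*\,w_*\hat b_t-\frac n{n+2}Y_0^*\,w_*^2 .$$
We have $w_*\phi^*_t=\hat b_t\,w(\phi^*)$, since both sides solve the same linear equation in $s$ and agree at $s=0$. Consider
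$$f=w_*^2\eta-\Lambda\,\psi(\phi^*)-\frac{w_*^2Y_0^*}{n+2}.$$
By Lemmas 5.3–5.5 and the first equation in (3.3),
$$Df+(n+2+nw(\phi^*)^2)f=\mathcal O(r_1^2).$$
Lemma 5.2 gives $f=\mathcal O(r_1^2)$.

Next, $Z=z-\frac12r^2\zeta_0$ satisfies $DZ=r^4(\eta-\frac12Y_3)+\mathcal O(r^6)$. Therefore
$$w_*^2\,DZ=r^4\big(\Lambda\,\psi(\phi^*)+R\big)+\mathcal O(r^4r_1^2),$$
where $R$ is independent of $s$ and $\|R\|_{s_1}\le C$. By Corollary 4.5, $Z\to\xi$ coefficientwise as $s\to\infty$. The second equation in (3.3) says that
$$\partial_s\big(e^{-4s}\Xi(\phi^*)\big)=-e^{-4s}\psi(\phi^*).$$
Integrating from $s_1$ to $\infty$, we arrive at
$$\Lambda\,\Xi(\hat b)=-w_*^2\,\xi+\Big[w_*^2Z(s_1)+\Lambda\int_0^{s_1}e^{-4s}\psi(\phi^*)\,ds-\tfrac14r_1^4R\Big]+\int_{s_1}^\infty\mathcal O(r^4r_1^2)\,ds .\tag{5.7}$$

### 5.4. The Lower Bound

**Proposition 5.6.** *The function $\xi$ is not of Gevrey class $\sigma$ near $t=0$ for any $\sigma<3/2$.*

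*Proof.* We estimate (5.7) in the norm $\|\cdot\|_{s_2}$, with $i=0$ and $s_2=4s_1=K/25$. Note that $\rho(s_2)=\rho(s_1)/2$.

Halving the radius in Lemma 5.4 gives $\|\hat b_t-\epsilon\|_{s_2}\le(1-\theta)\epsilon$. Both $\|w_*\|_{s_2}$ and $\|J^*-1\|_{s_2}$ tend to zero as $K\to\infty$. Together with Lemma 5.1(C), this shows that
$$\Big\|1+\frac{\Lambda}{(1+1/n)\epsilon^3}\Big\|_{s_2}\le\frac23 .$$
So $\Lambda$ has a bounded inverse.

The bracket in (5.7) has bounded norm. By (5.1) and Stirling's formula, the last integral has norm at most
$$Ce^{-2s_1}\int_{s_1}^\infty s^C\big(1+(s/s_2)^K\big)e^{-4s}ds\le\Big(e^{-1/50}\,\frac{25}{4e}\Big)^Ke^{o(K)} .$$
Using also the bound on $\Upsilon$ in (5.2), we obtain
$$\|(\Upsilon\Xi)(\hat b)\|_{s_2}\le C\|\xi\|_{s_2}+\Big(e^{-1/50}\,\frac{25}{4e}\Big)^Ke^{o(K)}.\tag{5.8}$$

To bound the left side from below, let $\beta$ and $\mathsf P$ be the Taylor polynomials of degree $2K$ of $\hat b$ and $(\Upsilon\Xi)(\hat b)$. On the circle $|t|=\rho(s_2)$ we have $|\beta-\epsilon t|\le(1-\theta)\epsilon|t|$ and $|\beta'|\le2\epsilon$. By Rouché's theorem, the only zero of $\beta$ inside this circle is a simple zero at the origin. The change of variables formula for residues gives
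$$\Psi_K=\frac1{2\pi i}\oint\mathsf P\,\beta^{-2K-1}\beta'\,dt .$$
Hence, by Proposition 3.2,
$$C\|(\Upsilon\Xi)(\hat b)\|_{s_2}\ge|\Psi_K|\,\big(\theta\epsilon\rho(s_2)\big)^{2K}=\Big(\theta^{10}\,\frac{25}{4e}\Big)^Ke^{o(K)}.\tag{5.9}$$

Now $\theta^{10}>e^{-1/50}$ and $25\,\theta^{10}/(4e)>2$. Comparing (5.8) and (5.9) yields, for all large $K$,
$$\sum_{k\le2K}\frac{|\xi^{(k)}(0)|}{k!}\Big(\frac{5\theta^4}{\epsilon\sqrt{\kappa K}}\Big)^k=\|\xi\|_{s_2}\ge2^K .$$
If $\xi$ were of Gevrey class $\sigma<3/2$ near $0$, the $k$-th term would be at most $C(CK^{\sigma-3/2})^k$. The sum would then remain bounded, a contradiction. ∎

## 6. A Vanishing Calibration

It remains to show that the submanifold $M$ defined by (2.1) and Corollary 4.5 minimizes area. The reason is that its dimension is of order $j$, while its curvature is only of order $\sqrt j/r$. In this section the constants $c$ and $C$ are independent of $j$, and $\epsilon$ is small depending on $j$.

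### 6.1. The Calibration

The link of $C$ is the $j$-fold product of a fixed compact submanifold of $\mathsf E$, scaled by $j^{-1/2}$. Its shape operators thus have Hilbert–Schmidt norm at most $C\sqrt j$ in unit normal directions. Its nearest-point projection acts factor by factor, and so is smooth up to distance $c/\sqrt j$.

By (4.4), at scale $r$ about any of its points, $M$ is a $C^2$-small graph over a translate of $C\times\{0\}\times\mathbb R$. Consequently, at a point of $M$ with $0<r<1/8$,
$$|A_\nu|^2\le Cj/r^2\qquad\text{for all unit normals }\nu,\tag{6.1}$$
and the nearest-point projection $\pi$ to $M$ is smooth on the ball of radius $cr/\sqrt j$ about that point.

**Proposition 6.1.** *If $j$ is large and $\epsilon$ is small, then on $\{|X|<1/9\}$ there is a bounded exact $(n+1)$-form $\Omega$ of comass at most one. It is continuous off $\Gamma_\xi$ and restricts to the volume form of $M$.*

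*Proof.* The volume form of $M$ is
$$\mathrm{vol}=r^{n-1}e^{U(\phi)}\sqrt{\det g}\ dr\wedge dt\wedge\omega,$$
where $\omega$ is a fixed invariant volume form on $\mathcal G/H_1^j$. Thus $\mathrm{vol}=d\beta$, with
$$\beta=\Big(\int_0^r\varrho^{n-1}e^{U}\sqrt{\det g}\,d\varrho\Big)\,dt\wedge\omega .$$
For small $\epsilon$ we have $|\beta|\le2r/n$.

Let $\delta$ be the distance to $M$. Put $\vartheta=\delta/(r\circ\pi)$ and $k=j^{3/2}$, and define
$$\Omega=d\big(\chi(\vartheta)\,\pi^*\beta\big),\qquad\chi(\vartheta)=(1-k\vartheta^2)_+^2 .$$
For large $j$, the set $\vartheta\le j^{-3/4}$ lies well inside the region where $\pi$ is smooth. The form $\chi\,\pi^*\beta$ therefore extends by zero to a $C^1$ form off $\Gamma_\xi$. It tends to zero at $\Gamma_\xi$, so its distributional derivative is the pointwise derivative $\Omega$. Clearly $\Omega$ restricts to $\mathrm{vol}$ on $M$.

At a point $x+\delta\nu$ with $x\in M$, the map $d\pi$ is orthogonal projection to $T_xM$ followed by $(1-\delta A_\nu)^{-1}$. By minimality and (6.1),
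$$\mathcal J:=|\pi^*\mathrm{vol}|=\det(1-\delta A_\nu)^{-1}\le e^{Cj\vartheta^2},\qquad|\pi^*\beta|\le2\mathcal J|\beta| .$$
Now
$$\Omega=\Big(\chi\,\pi^*\mathrm{vol}-\frac{\vartheta\chi'}{r}\pi^*(dr\wedge\beta)\Big)+\frac{\chi'}r\,d\delta\wedge\pi^*\beta ,$$
and the two summands are orthogonal. With $h=1-k\vartheta^2\in[0,1]$, we have $\chi=h^2$ and $|\chi'|=4k\vartheta h$. Hence
$$|\Omega|^2\le\mathcal J^2\Big[\Big(\chi+\frac{2\vartheta|\chi'|}n\Big)^2+\Big(\frac{4\chi'}n\Big)^2\Big]\le\mathcal J^2h^2\Big(1+\frac{256k^2\vartheta^2}{n^2}\Big)\le\exp\big((2Cj-2k+256j)\vartheta^2\big).$$
The last step uses $n\ge j$. For large $j$ the right side is at most one. The Euclidean norm of a form bounds its comass, so the proof is complete. ∎

### 6.2. Proof of Theorem 1.1

Choose $L$ as in Proposition 3.2. Choose $j$ large enough for Proposition 3.2, the estimates (5.2), and Proposition 6.1. For small $\epsilon$, let $M_\epsilon$ be the current of integration over $M\cap\{0<r\le1/10\}$.

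The slices $M\cap\{r=\varrho\}$ have area $O(\varrho^{n-1})$, so $M_\epsilon$ has no boundary on $\Gamma_\xi$. Its boundary is the slice $r=1/10$. This is real analytic, because $M$ is minimal by Lemma 2.3 and hence analytic [Mo].

Let $T$ be an integral current with $\partial T=\partial M_\epsilon$. Projection onto the convex set $\{|X|\le1/10\}$ does not increase mass, so we may assume that $T$ is supported there. Mollifying $\Omega$ gives smooth exact forms $\Omega_\delta$ of comass at most one, which converge boundedly to $\Omega$ off $\Gamma_\xi$. Thus
$$\mathbf M(M_\epsilon)=\lim_{\delta\to0}M_\epsilon(\Omega_\delta)=\lim_{\delta\to0}T(\Omega_\delta)\le\mathbf M(T).$$
The same argument applies to compact pieces of the lift to $\mathbb R^{N+2}$. This proves (I).

By Corollary 4.5, $\phi$, $p$ and $z_r$ tend to zero and $z_t\to\xi'$ as $r\to0$. The blow-ups of $M_\epsilon$ at each point of $\Gamma_\xi$ therefore converge, with multiplicity one, to the product of $C$ with the tangent line of $\Gamma_\xi$. Since $C$ is not a plane, every point of $\Gamma_\xi$ is singular, and all other interior points are regular. This proves (II) and (III).

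Finally, (IV) follows from Corollary 4.5 and Proposition 5.6. ∎

For Corollary 1.2, the product of the lift with $\mathbb R^{k-1}$ is calibrated by the wedge of $\Omega$ with the volume form of $\mathbb R^{k-1}$. Its singular set is the lift of $\Gamma_\xi$ times $\mathbb R^{k-1}$.
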